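\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Nz}{\mathbb N}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\hot}{\mathbin{\overline{\otimes}}}
\newcommand{\wt}{\widetilde}

\title{$L^2$-Invariants of $C^*$-algebras and McDuff factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Connes--Shlyakhtenko $L^2$-Betti numbers of a unital tracial $C^*$-algebra agree in every degree with those of the von Neumann algebra it generates. We then prove that all of them vanish for the hyperfinite ${\rm II}_1$ factor and for every McDuff factor. No continuity is imposed on chains or cochains. As an application, amenable finite von Neumann algebras, nuclear $C^*$-algebras and $\cZ$-stable $C^*$-algebras have vanishing $L^2$-Betti numbers in all positive degrees.
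\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Introduction}

This article is about the $L^2$-Betti numbers
\[\beta^{(2)}_k(A,\tau)=\dim_{M\hot M^o}\Tor_k^{A\otimes A^o}(M\hot M^o,A),\]
which A. Connes and D. Shlyakhtenko attached to a tracial algebra $(A,\tau)$ with enveloping von Neumann algebra $M$, see \cite{CS}. The definition ignores any topology on $A$, and this makes it hard to handle when $A$ is complete. The numbers are known to vanish for von Neumann algebras with diffuse center, see \cite{CS,l2coh}, and in positive degrees for dense sub-algebras with a F{\o}lner property, see \cite{AK}. For ${\rm II}_1$ factors, S. Popa and S. Vaes showed in \cite{PV} that a continuous variant of the first $L^2$-cohomology is always zero. The algebraic theory behaves differently. J. Huang, K. Kudaybergenov, F. Sukochev and B. Yan recently proved that $\beta_1^{(2)}(L\Fz_n)=\infty$ for $2\leq n<\infty$, and that $\beta_1^{(2)}$ of a ${\rm II}_1$ factor with separable pre-dual is either $0$ or $\infty$, see \cite{HKSY}. To our knowledge, no factor of type ${\rm II}_1$ was known to take the value $0$, and no $L^2$-Betti number of such a factor had been computed in a degree $k\geq2$.

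We prove two theorems. The first one concerns a weakly dense sub-$C^*$-algebra $A\subset M$. Using his rank metric, A. Thom showed in \cite[Cor. 3.3]{rank} that the auxiliary numbers
\[\Delta_k(A,\tau)=\dim_{M\hot M^o}\Tor_k^{M\otimes M^o}(M\hot M^o,M\otimes_AM)\]
are equal to $\beta_k^{(2)}(M,\tau)$. For the $L^2$-Betti numbers of $A$ itself, he obtained the corresponding equality in degree one, see \cite{l2coh}. In Theorem \ref{cstar} we show that
\[\beta_k^{(2)}(A,\tau)=\Delta_k(A,\tau)=\beta_k^{(2)}(M,\tau),\quad\forall k\geq0,\]
for every unital $C^*$-algebra and every tracial state, faithful or not.

The second theorem is our main result. It computes these numbers. Let $R$ be the hyperfinite ${\rm II}_1$ factor and let $P$ be any finite tracial von Neumann algebra. We show in Theorem \ref{main} that
\[\beta_k^{(2)}(P\hot R)=0,\quad\forall k\geq0.\]
This covers $R$ itself and all McDuff factors. Together, the two theorems give an analogue for operator algebras of the vanishing theorem of J. Cheeger and M. Gromov for amenable groups, see \cite{CG} and Corollary \ref{amenable}.

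Here is the idea in degree one. Let $\delta$ be a derivation from $M=P\hot R$ to the operators affiliated with $M\hot M^o$. It is inner on every sub-algebra with diffuse relative commutant. So we may assume that it vanishes on a tensor factor $Q\cong R$ of $R$, and it then vanishes on everything that commutes with a diffuse sub-algebra of $Q$. Such elements span a dense subspace, but density is of no use for a discontinuous map. In Section \ref{comm} we show that every $x\in M$ is a \emph{finite} sum
\[x=y_0+[b_1,y_1]+\dots+[b_l,y_l],\]
where $b_s\in Q$ and each $y_s$ is an affiliated operator that commutes with a diffuse subfactor of $Q$. Since $\delta$ extends to affiliated operators, this forces $\delta(x)=0$. The decomposition is compatible with all linear relations over the commutant of $Q$, which allows an induction on the degree in Section \ref{vanishing}. Relative bar resolutions were used in this context in \cite{l2coh}, and inductions of a similar kind are familiar for groups, see \cite{BFS}.

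Our method needs non-commuting central sequences. It does not settle the case of property $\Gamma$, see Remark \ref{open}.

\subsection{Dimension theory}

Algebras are unital and complex unless stated otherwise, and $\otimes$ is the algebraic tensor product. A finite tracial von Neumann algebra carries a fixed faithful normal tracial state $\tau$, and inclusions preserve it. Separability of pre-duals is assumed only in Section \ref{applications}. We write $M^e=M\otimes M^o$ and $N=M\hot M^o$.

We use the dimension function of W. L\"uck, see \cite[Ch. 6]{L}. An $N$-module has dimension zero if and only if it contains no non-zero finitely generated projective module. Such modules are closed under sub-quotients, extensions and direct sums. A map whose kernel and cokernel have dimension zero is called a \emph{dimension isomorphism}.

For a finite tracial von Neumann algebra $P$, let $\cU(P)$ be its algebra of affiliated operators. We also need the Arens algebra
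\[\wt P=\bigcap_{1\leq p<\infty}L^p(P,\tau)\subset\cU(P).\]
By H\"older's inequality, it is an algebra whose multiplication is continuous for the family of norms $\|\cdot\|_p$. Trace preserving conditional expectations are contractions for each of these norms.

\begin{lemma}\label{flat}
Let $Q\subset P$ be finite tracial von Neumann algebras and let $B$ be an algebra with $Q\subset B\subset\cU(Q)$. Every left or right $B$-sub-module of $\cU(P)$ is flat.
\end{lemma}
\begin{proof}
By symmetry it is enough to treat left modules. Suppose $rx=0$, where $r$ is a row of length $n$ over $B$ and $x$ is a column over the module. Let $e\in M_n(Q)$ be the support projection of $r$. Then $e=r'r$ for a column $r'$ over $\cU(Q)$. Hence $x=(1-e)x$ and $r(1-e)=0$. This is the equational criterion for flatness.
\end{proof}

In particular $\cU(N)$ is flat over $N$, so that $\cU(N)\otimes_NK=0$ implies $\dim_NK=0$.

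\subsection{Hochschild homology}

We write $H_k(B,Y)$ for the Hochschild homology of an algebra $B$ with coefficients in a bi-module $Y$, see \cite[Ch. 9]{W}. It is computed by the complex $Y\otimes B^{\otimes *}$. The formula $a\xi b=\xi(b\otimes a^o)$ makes $N$ an $M$-bi-module and $\cU(N)$ a $\cU(M)$-bi-module. We have
\[\beta_k^{(2)}(A,\tau)=\dim_NH_k(A,N),\qquad H_k(A,\cU(N))=\cU(N)\otimes_NH_k(A,N).\]
The following facts are standard.

\begin{lemma}\label{hoch}
Let $B\subset C$ and $D$ be algebras and let $k\geq0$.
\begin{enumerate}
\item If $C$ is flat as a left $B$-module and $Z$ is a $C$-$B$-bi-module, then $z\mapsto z\otimes1$ induces an isomorphism $H_k(B,Z)\to H_k(C,Z\otimes_BC)$.
\item Let $\cdots\to Y_1\to Y_0\to Y\to0$ be an exact sequence of $B$-bi-modules with $H_q(B,Y_j)=0$ for $j\geq1$ and $q<k$. Then $H_k(B,Y_0)\to H_k(B,Y)$ is surjective.
\item If $Y$ is a $B\otimes D$-bi-module and $H_q(D,Y)=0$ for all $q\leq k$, then $H_k(B\otimes D,Y)=0$.
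\item If $Y$ is a $C$-bi-module and $c\in C$ commutes with $B$, then $y\mapsto cy$ and $y\mapsto yc$ induce the same map $H_k(B,Y)\to H_k(C,Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both sides are homological $\delta$-functors of $Z$, and both vanish in positive degrees on direct sums of copies of $C\otimes B$. In degree zero, an inverse is induced by $z\otimes c\mapsto cz$.

(2) Use the spectral sequence $E^1_{j,q}=H_q(B,Y_j)\Rightarrow H_{j+q}(B,Y)$.

(3) The tensor product of the bar resolutions of $B$ and $D$ gives a spectral sequence $E^2_{j,q}=H_j(B,H_q(D,Y))\Rightarrow H_{j+q}(B\otimes D,Y)$.

(4) A homotopy is given by
\[y\otimes a_1\otimes\dots\otimes a_k\mapsto\sum_{i=0}^k(-1)^i\,y\otimes a_1\otimes\dots\otimes a_i\otimes c\otimes a_{i+1}\otimes\dots\otimes a_k.\qedhere\]
\end{proof}

For $B\subset C$ and a $C$-bi-module $Y$, we will use the relative bar resolution
\begin{equation}\label{bar}
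\cdots\to Y\otimes_BC\otimes_BC\to Y\otimes_BC\to Y\to0.
\end{equation}
This complex of $C$-bi-modules is exact, since $z\mapsto\pm z\otimes1$ contracts it.

\section{$L^2$-Betti numbers for $C^*$-algebras}

\subsection{Normed modules}

M. Wodzicki proved that closed one-sided ideals of $C^*$-algebras are flat, see \cite{Wod}. The factorization technique behind his result also gives the following lemma, in which $\Tor$ is the algebraic functor.

\begin{lemma}\label{normed}
Let $A$ be a unital $C^*$-algebra, $E$ a normed right $A$-module and $F$ a normed left $A$-module. Then $\Tor_k^A(E,F)=0$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Since $\Tor$ commutes with directed unions, we may assume that $E$ is finitely generated. Then $E\cong A^m/K$, where $K$ is a closed sub-module. For $k\geq2$ we have $\Tor_k^A(E,F)=\Tor_{k-1}^A(K,F)$, and $K$ is again a normed module. By induction, it suffices to treat $k=1$, that is, to show that $K\otimes_AF\to F^m$ is injective.

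Let $r_1,\dots,r_n\in K$ and $f=(f_i)\in F^n$ satisfy $\sum_ir_if_i=0$. Let $r\in M_{m,n}(A)$ have the columns $r_i$, and put $h=(rr^*)^{1/4}$. This is a norm limit of polynomials in $rr^*$ without constant term, so its columns $h_1,\dots,h_m$ lie in $K$. As $\varepsilon\downarrow0$, the functions $t^2/(t+\varepsilon)$ converge to $t$ uniformly on $[0,\infty)$. By the $C^*$-identity, $(h+\varepsilon)^{-1}r$ therefore converges in norm to some $s\in M_{m,n}(A)$ with $hs=r$. Moreover $sf=\lim(h+\varepsilon)^{-1}rf=0$. It follows that
\[\sum_ir_i\otimes f_i=\sum_jh_j\otimes(sf)_j=0\]
in $K\otimes_AF$.
\end{proof}

\subsection{Comparison with the weak closure}

Following \cite{rank}, the rank of an element $\xi$ of an $M$-bi-module is
\[[\xi]=\inf\{\tau(p)+\tau(q)\colon p,q\in M\mbox{ projections},\ p^\perp\xi q^\perp=0\}.\]
It is sub-additive and satisfies $[a\xi b]\leq[\xi]$ for $a,b\in M$, see Lemma 2.1 and the proof of Lemma 2.5 in \cite{rank}. Hence the elements of rank zero form a sub-bi-module. The next lemma is a special case of \cite[Thm. 2.9]{rank}. We include a direct proof.

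\begin{lemma}\label{rankzero}
If all elements of an $M$-bi-module $J$ have rank zero, then $\Tor_k^{M^e}(N,J)$ has dimension zero for all $k\geq0$.
\end{lemma}
\begin{proof}
Let $\xi\in J$. Choose projections with $p_n^\perp\xi q_n^\perp=0$ and $\tau(p_n)+\tau(q_n)\leq2^{-n}$. After passing to $\bigvee_{m\geq n}p_m$ and $\bigvee_{m\geq n}q_m$, we get increasing projections $e_n=p_n^\perp\otimes(q_n^\perp)^o\in M^e$ with $e_n\xi=0$ and $\tau(e_n)\to1$. The module $F=M^e/\bigcup_nM^ee_n$ maps to $J$ by $1\mapsto\xi$. It is flat, being a directed colimit of the projective modules $M^e/M^ee_n$. Its generator has rank zero, and hence so do all its elements. Finally, $N\otimes_{M^e}F$ is a quotient of $N(1-e_n)$ for every $n$, and so has dimension zero.

Thus $J$ is a quotient of a direct sum of such modules, and all elements of the kernel again have rank zero. Iterating, we get a flat resolution of $J$ whose terms have dimension zero after tensoring with $N$.
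\end{proof}

\begin{theorem}\label{cstar}
Let $A$ be a unital $C^*$-algebra with a tracial state $\tau$. Let $\pi$ be the GNS representation and put $M=\pi(A)''$. For every $k\geq0$, the first of the natural maps
\[H_k(A,N)\to\Tor_k^{M^e}(N,M\otimes_AM)\to H_k(M,N)\]
is an isomorphism and the second is a dimension isomorphism. In particular,
\[\beta_k^{(2)}(A,\tau)=\Delta_k(A,\tau)=\beta_k^{(2)}(M,\tau).\]
\end{theorem}
\begin{proof}
The two-sided bar complex $M\otimes A^{\otimes *}\otimes M$ computes $\Tor_*^A(M,M)$. By Lemma \ref{normed}, it is a free resolution of the $M$-bi-module $M\otimes_AM$. Applying $N\otimes_{M^e}-$ turns it into the Hochschild complex of $A$. This proves the first claim.

For the second claim we argue as in \cite[Sec. 3.2]{rank}. The kernel $J$ of the multiplication map $M\otimes_AM\to M$ is generated by the elements $dx=x\otimes1-1\otimes x$ with $x\in M$. Let $\varepsilon>0$. By the non-commutative Lusin theorem \cite[Thm. 2.7.3]{Ped}, there is $a\in A$ such that the support projection $q$ of $y=x-\pi(a)$ has trace less than $\varepsilon$. If $p$ is the range projection of $y$, then $p^\perp(dx)q^\perp=p^\perp(dy)q^\perp=0$. Hence $[dx]\leq2\varepsilon$, and all elements of $J$ have rank zero. Now apply Lemma \ref{rankzero} and the long exact sequence.
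\end{proof}

\section{Commutators in the hyperfinite factor}\label{comm}

\subsection{Definition}

Let $P$ be a finite tracial von Neumann algebra. We call $Q\subset P$ a \emph{split subfactor} if $Q$ is isomorphic to the hyperfinite ${\rm II}_1$ factor and $P$ is generated by $Q$ and $Q'\cap P$. In this case $P=Q\hot(Q'\cap P)$. A split subfactor of a split subfactor is split. We allow $Q=P$.

In this section, $\cC=\bigotimes_{j\geq1}M_2(\Cz)$ is the algebraic infinite tensor product and $R$ is its weak closure.

\begin{definition}
A subset of $R$ is \emph{attainable} if it is contained in
\[[b_1,Q_1'\cap R]+\dots+[b_l,Q_l'\cap R]\]
for some $l\in\Nz$, some $b_1,\dots,b_l\in R$ and some split subfactors $Q_1,\dots,Q_l\subset R$.
\end{definition}

Finite unions, linear spans and automorphic images of attainable sets are attainable. We are going to show that all elements of trace zero in $\cC$ can be reached with a single choice of the $b_s$ and $Q_s$.

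\subsection{Pauli strings}

Let $X,Y,Z\in M_2(\Cz)$ be the Pauli matrices. Put $V=\bigoplus_{j\geq1}V_j$ with $V_j=\Fz_2^2$, where $\Fz_2$ is here the field with two elements. Let $\omega$ be the orthogonal sum of the non-degenerate alternating forms on the $V_j$. For $v=(v_j',v_j'')_j\in V$ we set $\sigma(v)=\bigotimes_jX^{v_j'}Z^{v_j''}$. These unitaries form a basis of $\cC$ which is orthonormal in $L^2(R)$, and
\[\sigma(u)\sigma(v)=\pm\sigma(u+v),\qquad\sigma(u)\sigma(v)=(-1)^{\omega(u,v)}\sigma(v)\sigma(u).\]
The length $\ell(v)$ of $v\neq0$ is the largest $j$ for which the $j$-th component is non-zero.

\begin{lemma}\label{pauli}
Let $v_1,v_2,\dots\in V$ be non-zero with $\ell(v_{n+1})\geq\ell(v_n)+3$ for all $n$. Then the set $\{\sigma(v_n)\colon n\geq1\}$ is attainable.
\end{lemma}
\begin{proof}
Put $m_n=\ell(v_n)$. We construct vectors $u_n\in V$ of length $m_n+1$ by induction. Suppose that $u_1,\dots,u_{n-1}$ are given. Consider the vectors $v_1,\dots,v_n$ and $u_1,\dots,u_{n-1}$, together with a basis of each $V_{m_j+2}$ for $j<n$. They lie in $V_1\oplus\dots\oplus V_{m_n}$, and a comparison of lengths shows that they are linearly independent. Since $\omega$ is non-degenerate on this space, it contains a vector $u$ with $\omega(u,v_n)=1$ and
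\[\omega(u,v_j)=\omega(u,u_j)=\omega(v_n,u_j),\qquad\omega(u,w)=\omega(v_n,w)\]
for all $j<n$ and $w\in V_{m_j+2}$. Let $u_n$ be the sum of $u$ and a non-zero vector of $V_{m_n+1}$. It satisfies the same equations.

Put $h_n=u_n+v_n$. The equations give $\omega(h_n,u_n)=1$ and $\omega(h_n,u_j)=\omega(h_j,u_n)=0$ for $j<n$. Moreover, $h_n$ is orthogonal to $V_{m_j+2}$ for all $j$. For $j<n$ this holds by construction, and for $j\geq n$ it holds because $\ell(h_n)=m_n+1$. Hence $\sigma(h_n)$ commutes with the split subfactor generated by the tensor factors in the positions $m_j+2$, $j\geq1$. With $b=\sum_j2^{-j}\sigma(u_j)$ we obtain
\[[b,\sigma(h_n)]=2^{1-n}\sigma(u_n)\sigma(h_n)=\pm2^{1-n}\sigma(v_n).\qedhere\]
\end{proof}

\subsection{Change of frame}

Lemma \ref{pauli} only reaches sparse families. To reach everything, we apply it in several coordinate systems. Consider the Jordan--Wigner generators
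\[\gamma_{2j-1}=Z^{\otimes(j-1)}\otimes X,\qquad\gamma_{2j}=Z^{\otimes(j-1)}\otimes Y.\]
Let $H$ be their real linear span, with the inner product $\langle x,y\rangle=\tau(x^*y)$. Then $xy+yx=2\langle x,y\rangle$ for $x,y\in H$, and $\cC$ is the complex Clifford algebra of $H$.

A \emph{frame} is an orthonormal sequence $f_1,f_2,\dots$ which spans $H$ algebraically. Its \emph{monomials} are the products $f_I=f_{i_1}\cdots f_{i_r}$, where $I=\{i_1<\dots<i_r\}$ and $f_\emptyset=1$.

\begin{lemma}\label{frame}
Let $(f_i)$ be a frame. Every set of monomials $f_I$ with $I\neq\emptyset$, for which the numbers $\max I$ are pairwise distinct, is attainable.
\end{lemma}
\begin{proof}
The map $\gamma_i\mapsto f_i$ extends to a $*$-automorphism of $\cC$. It preserves the unique trace and so extends to $R$. We may therefore assume that $f_i=\gamma_i$. Now $\gamma_I$ is a scalar multiple of some $\sigma(v)$ with $\ell(v)=\lceil\frac12\max I\rceil$. Divide the set into six parts according to the residue of $\max I$ modulo $6$. Each part is attainable by Lemma \ref{pauli}; a finite part is first extended to an infinite sequence.
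\end{proof}

\begin{theorem}\label{attain}
The set $\{x\in\cC\colon\tau(x)=0\}$ is attainable.
\end{theorem}
\begin{proof}
This set is spanned by the $\gamma_I$ with $I\neq\emptyset$. Let $\Sigma=\{j_1<j_2<\cdots\}$ be either the set of odd or the set of even positive integers. It suffices to show that $\{\gamma_I\colon\max I\in\Sigma\}$ is attainable.

We partition $\Nz=\{1,2,\dots\}$ into finite sets $K_0,K_1,\dots$. Let $K_0$ consist of the least element of $\Nz\setminus\Sigma$. For $n\geq1$, put $d_n=2^{|K_0|+\dots+|K_{n-1}|}$, and let $K_n$ consist of $j_n$ and the $d_n^2-1$ least elements of $\Nz\setminus\Sigma$ that have not been used yet. Then $K_0\cup\dots\cup K_{n-1}$ contains every $i<j_n$.

Let $H_n$ be the real span of the $\gamma_i$ with $i\in K_n$, and let $C_n$ be the real unital algebra generated by $H_0+\dots+H_{n-1}$. With the inner product $\tau(x^*y)$, the algebra $C_n$ is a Euclidean space of dimension $d_n$. The monomials in any ordered orthonormal basis of $H_0+\dots+H_{n-1}$ form an orthonormal basis of $C_n$. Every $\gamma_I$ with $\max I=j_n$ lies in $C_n\gamma_{j_n}$, so it is enough to show that $\bigcup_nC_n\gamma_{j_n}$ is attainable.

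Below, sums over $u$ run through an orthonormal basis of $C_n$, and they do not depend on its choice. Since $\dim H_n=d_n^2$, there is an isometric isomorphism
\[\iota_n^+\colon C_n\otimes_\Rz C_n\to H_n\qquad\mbox{with}\qquad\iota_n^+\Big(d_n^{-1/2}\sum_uu\otimes u\Big)=\gamma_{j_n}.\]
Let $\iota_n^-$ be $\iota_n^+$ followed by the reflection $x\mapsto x-2\langle x,\gamma_{j_n}\rangle\gamma_{j_n}$ of $H_n$. Define real linear maps
\[G_n^\pm\colon C_n\to\cC,\qquad G_n^\pm(a)=\sum_uu\cdot\iota_n^\pm(a\otimes u).\]
Since $\langle\iota_n^+(a\otimes u),\gamma_{j_n}\rangle=d_n^{-1/2}\langle a,u\rangle$, we have
\begin{equation}\label{difference}
G_n^+(a)-G_n^-(a)=2d_n^{-1/2}\,a\gamma_{j_n},\quad\forall a\in C_n.
\end{equation}

Now fix a sign. We build a frame by listing orthonormal bases of $H_0,H_1,\dots$ one after the other. Start with any unit vector of $H_0$. Once the bases of $H_0,\dots,H_{n-1}$ are chosen, let $\mathcal B_n$ be the set of their monomials. This is an orthonormal basis of $C_n$. As a basis of $H_n$, take the vectors $\iota_n^\pm(a\otimes u)$ with $a,u\in\mathcal B_n$, in any order. The products
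\[u\cdot\iota_n^\pm(a\otimes u),\qquad n\geq1,\quad a,u\in\mathcal B_n,\]
are monomials of this frame, and their last letters are pairwise distinct. By Lemma \ref{frame}, they form an attainable set. Computing $G_n^\pm$ in the basis $\mathcal B_n$, we see that their span contains $G_n^\pm(C_n)$ for all $n$. This holds for both signs, so the theorem follows from \eqref{difference}.
\end{proof}

\subsection{Decomposition of bi-modules}

Theorem \ref{attain} gives no useful bounds for the norms of the solutions. We do not need any, because $R$ can be embedded so sparsely that the coefficients of a given element decay at any prescribed rate.

\begin{proposition}\label{decomp}
Let $Q\subset P$ be a split subfactor and let $B$ be the Arens algebra of $Q'\cap P$. Let $L\subset\wt P$ be a finitely generated $B$-sub-bi-module. There exist elements $b_1,\dots,b_l\in Q$, split subfactors $Q_0,\dots,Q_l\subset Q$ and $B$-bi-module maps $\theta_s\colon L\to Q_s'\cap\wt P$, for $0\leq s\leq l$, such that
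\[x=\theta_0(x)+\sum_{s=1}^l[b_s,\theta_s(x)],\quad\forall x\in L.\]
\end{proposition}
\begin{proof}
By Theorem \ref{attain}, there are $b_s\in R$, split subfactors $Q_s\subset R$ and elements $y_{v,s}\in Q_s'\cap R$ such that $\sigma(v)=\sum_{s=1}^l[b_s,y_{v,s}]$ for all $v\neq0$. Put
\[c_v=1+\sum_{s=1}^l\|y_{v,s}\|,\qquad\lambda_n=\sum_{\ell(v)=n}c_v.\]

Write $Q$ as the infinite tensor product of algebras $D_j\cong M_2(\Cz)$. Let $E_t$ be the conditional expectation of $P$ onto the algebra generated by $Q'\cap P$ and $D_1,\dots,D_{t-1}$. The union of these algebras is dense in $L^p(P)$ for $p<\infty$, so $\|x-E_t(x)\|_p\to0$ for all $x\in\wt P$. Let $F$ be a finite generating set of $L$, and choose $t_1<t_2<\cdots$ with
\[\|x-E_{t_n}(x)\|_n\leq2^{-n}/\lambda_n,\quad\forall x\in F.\]
We identify $R$ with the subfactor of $Q$ generated by the $D_{t_n}$, with $D_{t_n}$ as its $n$-th tensor factor. Then $Q_0=R$ and $Q_1,\dots,Q_l$ are split subfactors of $Q$.

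Let $E$ be the conditional expectation onto $R'\cap P$. For $x\in\wt P$ put $x_v=E(\sigma(v)^*x)$. These elements commute with $R$, and $x=\sum_v\sigma(v)x_v$ in $L^2(P)$. If $\ell(v)=n$, then some unitary of $D_{t_n}$ anti-commutes with $\sigma(v)$. This unitary commutes with $E_{t_n}(x)$, and $E$ is invariant under conjugation by it. Hence $E(\sigma(v)^*E_{t_n}(x))=0$. For $x\in F$ and $\ell(v)=n\geq p$, we conclude that $\|x_v\|_p\leq2^{-n}/\lambda_n$. Therefore
\begin{equation}\label{summable}
\sum_{v\neq0}c_v\|x_v\|_p<\infty,\quad\forall p<\infty.
\end{equation}
Since $(axa')_v=ax_va'$ for $a,a'\in B$, H\"older's inequality extends \eqref{summable} from $x\in F$ to all $x\in L$. We can thus define
\[\theta_0(x)=x_0,\qquad\theta_s(x)=\sum_{v\neq0}y_{v,s}x_v\quad(1\leq s\leq l),\]
with convergence in every $L^p(P)$, $p<\infty$. The element $\theta_s(x)$ commutes with $Q_s$. The maps $\theta_s$ are $B$-bi-module maps, since $B$ commutes with $R$. Finally,
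\[\sum_{s=1}^l[b_s,\theta_s(x)]=\sum_{v\neq0}\sum_{s=1}^l[b_s,y_{v,s}]x_v=\sum_{v\neq0}\sigma(v)x_v=x-x_0.\qedhere\]
\end{proof}

\section{McDuff factors and the vanishing theorem}\label{vanishing}

\subsection{Acyclic bi-modules}

From now on, $R$ denotes any copy of the hyperfinite ${\rm II}_1$ factor.

\begin{definition}
Let $k\geq-1$. An $\wt R$-bi-module $X$ is \emph{$k$-acyclic} if $H_q(\wt Q,X)=0$ for all $0\leq q\leq k$ and all split subfactors $Q\subset R$.
\end{definition}

The condition is empty for $k=-1$. If $X$ is $k$-acyclic and $Q\subset R$ is split, then $X$ is also $k$-acyclic as a $\wt Q$-bi-module. We will prove the following statement by induction on $k$.

\begin{itemize}
\item[$({\rm A}_k)$] For every split subfactor $R\subset P$ and every $k$-acyclic $\wt R$-bi-module $X$, the $\wt R$-bi-module $X\otimes_{\wt R}\wt P$ is $k$-acyclic.
\end{itemize}

\begin{lemma}\label{onto}
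Let $k\geq0$ and assume $({\rm A}_{k-1})$. Let $R\subset P$ be a split subfactor and let $Y$ be a $\wt P$-bi-module which is $(k-1)$-acyclic as an $\wt R$-bi-module. Then $H_k(\wt R,Y)\to H_k(\wt P,Y)$ is surjective.
\end{lemma}
\begin{proof}
Put $Z_0=Y$ and $Z_{j+1}=Z_j\otimes_{\wt R}\wt P$. By $({\rm A}_{k-1})$, every $Z_j$ is $(k-1)$-acyclic as an $\wt R$-bi-module. The resolution \eqref{bar} for $\wt R\subset\wt P$ has the terms $Y_j=Z_j\otimes_{\wt R}\wt P$. Lemma \ref{flat} and Lemma \ref{hoch}(1) give $H_q(\wt P,Y_j)=H_q(\wt R,Z_j)$. This vanishes for $q<k$, and it equals $H_k(\wt R,Y)$ for $j=0$ and $q=k$. The claim follows from Lemma \ref{hoch}(2).
\end{proof}

\begin{proposition}\label{tensor}
The statement $({\rm A}_k)$ holds for all $k\geq-1$.
\end{proposition}
\begin{proof}
There is nothing to prove for $k=-1$. Let $k\geq0$ and assume $({\rm A}_{k-1})$. Let $R\subset P$ be split, let $X$ be $k$-acyclic and put $Y=X\otimes_{\wt R}\wt P$. We know that $Y$ is $(k-1)$-acyclic. Given a split subfactor $Q\subset R$, we have to show that $H_k(\wt Q,Y)=0$.

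Write $Q=S\hot T$ with hyperfinite ${\rm II}_1$ factors $S$ and $T$. Both are split in $Q$, in $R$ and in $P$. Put $B=\wt S$. For every $B$-sub-bi-module $L\subset\wt P$, the natural map $X\otimes_BL\to Y$ induces a map
\[\phi_L\colon H_k(B,X\otimes_BL)\to H_k(\wt Q,Y).\]
We show that $\phi_{\wt P}$ is surjective and zero.

\vspace{.2cm}

\emph{Step 1: $\phi_{\wt P}$ is surjective.} Take the resolution \eqref{bar} of $X$ for $B\subset\wt R$ and apply $-\otimes_{\wt R}\wt P$, which is exact by Lemma \ref{flat}. We get an exact sequence
\[\cdots\to X\otimes_B\wt R\otimes_B\wt R\otimes_B\wt P\to X\otimes_B\wt R\otimes_B\wt P\to X\otimes_B\wt P\to Y\to0.\]
Repeated use of $({\rm A}_{k-1})$ for $S\subset R$ and $S\subset P$ shows that its terms are $(k-1)$-acyclic $B$-bi-modules. By Lemma \ref{hoch}(2), the map $H_k(B,X\otimes_B\wt P)\to H_k(B,Y)$ is surjective. By Lemma \ref{onto} for $S\subset Q$, so is $H_k(B,Y)\to H_k(\wt Q,Y)$.

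\vspace{.2cm}

\emph{Step 2: $\phi_L=0$ if $L=W'\cap\wt P$ for a split subfactor $W\subset T$.} The algebra $D=\wt W$ commutes with $B$ and with $L$. The formula
\[d(\xi\otimes x)d'=d\xi d'\otimes x,\qquad d,d'\in D,\]
therefore makes $X\otimes_BL$ a $B\otimes D$-bi-module, and $X\otimes_BL\to Y$ is a map of $B\otimes D$-bi-modules. Thus $\phi_L$ factors through $H_k(B\otimes D,X\otimes_BL)$. The left $B$-module $L$ is flat by Lemma \ref{flat}. Since $X$ is $k$-acyclic and $W$ is split in $R$, we get
\[H_q(D,X\otimes_BL)=H_q(D,X)\otimes_BL=0,\quad\forall q\leq k.\]
Lemma \ref{hoch}(3) now gives $H_k(B\otimes D,X\otimes_BL)=0$.

\vspace{.2cm}

\emph{Step 3: $\phi_{\wt P}=0$.} The functor $H_k(B,X\otimes_B-)$ commutes with directed colimits. So it is enough to show $\phi_L=0$ for finitely generated $L$. Since $S\subset T'\cap P$, Proposition \ref{decomp} for $T\subset P$ provides elements $b_s\in T$, split subfactors $Q_s\subset T$ and $B$-bi-module maps $\theta_s\colon L\to L_s=Q_s'\cap\wt P$. For $\xi\in X$ and $x\in L$, the following equality holds in $Y$:
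\[\xi\otimes x=\xi\otimes\theta_0(x)+\sum_{s=1}^l\xi b_s\otimes\theta_s(x)-\sum_{s=1}^l\big(\xi\otimes\theta_s(x)\big)b_s.\]
As $b_s$ commutes with $B$, each summand defines a $B$-bi-module map $X\otimes_BL\to Y$. By Lemma \ref{hoch}(4), we can replace $(\xi\otimes\theta_s(x))b_s$ by $b_s\xi\otimes\theta_s(x)$ without changing the induced map to $H_k(\wt Q,Y)$. After this replacement, each summand is a $B$-bi-module map $X\otimes_BL\to X\otimes_BL_s$ followed by the natural map to $Y$. Hence $\phi_L$ is a sum of maps which factor through the $\phi_{L_s}$, and these vanish by Step 2.
\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{theorem}\label{main}
Let $P$ be a finite tracial von Neumann algebra, let $R$ be the hyperfinite ${\rm II}_1$ factor and put $M=P\hot R$. Then
\[H_k\big(M,\cU(M\hot M^o)\big)=0\qquad\mbox{and}\qquad\beta_k^{(2)}(M,\tau)=0,\quad\forall k\geq0.\]
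\end{theorem}
\begin{proof}
Put $X=\cU(N)$. If $w\in M$ is self-adjoint with non-atomic distribution $\mu$, then the diagonal is a null set for $\mu\times\mu$. So $w\otimes1-1\otimes w^o$ is invertible in $\cU(N)$, and $\xi\mapsto\xi w-w\xi$ is a bijection of $X$. The Hochschild homology of the polynomial ring $\Cz[w]$ consists of the kernel and the cokernel of this map. Hence $H_q(\Cz[w],X)=0$ for all $q$.

We claim that $X$ is a $k$-acyclic $\wt R$-bi-module for every $k$. Assume that it is $(k-1)$-acyclic, and let $Q=S\hot T\subset R$ be split, with hyperfinite ${\rm II}_1$ factors $S$ and $T$. By Proposition \ref{tensor} and Lemma \ref{onto}, the map $H_k(\wt S,X)\to H_k(\wt Q,X)$ is surjective. Choose $w\in T$ as above. The map factors through $H_k(\wt S\otimes\Cz[w],X)$, which is zero by Lemma \ref{hoch}(3). This proves the claim. Lemma \ref{onto} for $R\subset M$ now shows that $H_k(\wt M,X)=0$ for all $k$.

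It remains to pass from $\wt M$ to $M$. Let $B$ be either of these two algebras. For $c\in\cU(M)$, both $t=(1+cc^*)^{-1}$ and $tc$ lie in $M$. So in $X\otimes_B\cU(M)$ we have
\[\xi\otimes c=\xi t^{-1}\otimes tc=\xi c\otimes1,\]
and $X\otimes_B\cU(M)\to X$ is an isomorphism. By Lemma \ref{flat} and Lemma \ref{hoch}(1), $H_k(B,X)\cong H_k(\cU(M),X)$. Therefore $H_k(M,X)\cong H_k(\wt M,X)=0$. Since $H_k(M,X)=\cU(N)\otimes_NH_k(M,N)$, the module $H_k(M,N)$ has dimension zero.
\end{proof}

By \cite[Cor. 3.7]{l2coh}, the algebraic Hochschild cohomology $H^k(M,\cU(N))$ is the $\cU(N)$-linear dual of $H_k(M,\cU(N))$. For McDuff factors, we can thus remove the continuity assumption from the theorem of Popa and Vaes and extend it to all degrees.

\begin{corollary}
If $M=P\hot R$, then $H^k(M,\cU(M\hot M^o))=0$ for all $k\geq0$. In particular, every derivation $M\to\cU(M\hot M^o)$ is inner.
\end{corollary}

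\subsection{Amenable algebras}\label{applications}

Let $\cZ$ be the Jiang--Su algebra, see \cite{JS}. Recall that $A$ is called $\cZ$-stable if $A\cong A\otimes_{\min}\cZ$.

\begin{corollary}\label{amenable}
The following statements hold.
\begin{enumerate}
\item If $(M,\tau)$ is an amenable finite tracial von Neumann algebra with separable pre-dual, then $\beta_k^{(2)}(M,\tau)=0$ for all $k\geq1$. If $M$ is diffuse, this also holds for $k=0$.
\item If $A$ is a separable unital nuclear $C^*$-algebra, then $\beta_k^{(2)}(A,\tau)=0$ for every tracial state $\tau$ and all $k\geq1$.
\item If $A$ is a unital $\cZ$-stable $C^*$-algebra, then $\beta_k^{(2)}(A,\tau)=0$ for every tracial state $\tau$ and all $k\geq0$.
\item If $\Gamma$ is a countable amenable group, then
\[\beta_k^{(2)}(L\Gamma,\tau)=\beta_k^{(2)}(C_r^*\Gamma,\tau)=\beta_k^{(2)}(\Gamma),\quad\forall k\geq0.\]
\end{enumerate}
\end{corollary}
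\begin{proof}
(1) Let $z_1,z_2,\dots$ be the minimal central projections of $M$, and let $z_0$ be the complement of their sum. The algebra $Mz_0$ is zero or has diffuse center, so its $L^2$-Betti numbers vanish by \cite[Thm. 2.2]{l2coh}. By the theorem of Connes \cite{Con}, each $Mz_i$ with $i\geq1$ is a matrix algebra or is isomorphic to $R$. Matrix algebras have no Hochschild homology in positive degrees, and they do not occur if $M$ is diffuse. For $R$ we have Theorem \ref{main}.

Put $r_n=1-z_0-\dots-z_n$. The $L^2$-homology of a finite direct sum of algebras is the direct sum of their $L^2$-homologies, see \cite[Sec. 2]{CS}. Hence $(1-r_n\otimes r_n^o)H_k(M,N)$ has dimension zero for the degrees $k$ in question. A finitely generated projective sub-module of $H_k(M,N)$ is therefore annihilated by all the central projections $1-r_n\otimes r_n^o$. These increase to $1$, so the sub-module is zero.

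(2) The weak closure of $A$ in the GNS representation is amenable, see \cite{EL}. Apply (1) and Theorem \ref{cstar}.

(3) The algebra $\cZ$ is simple, nuclear and infinite-dimensional, and it has a unique tracial state. So its weak closure in the GNS representation of $(A\otimes_{\min}\cZ,\tau)$ is a hyperfinite ${\rm II}_1$ factor. This subfactor is split, and Theorems \ref{main} and \ref{cstar} apply.

(4) The first equality follows from Theorem \ref{cstar}. If $\Gamma$ is finite, then $L\Gamma=\Cz\Gamma$, and the second equality is \cite[Prop. 2.3]{CS}. If $\Gamma$ is infinite, then $L\Gamma$ is diffuse and amenable, and all the numbers are zero by (1) and \cite{CG}.
\end{proof}

\begin{remark}\label{open}
By Theorem \ref{main} and \cite{HKSY}, the set of first $L^2$-Betti numbers of ${\rm II}_1$ factors with separable pre-dual is exactly $\{0,\infty\}$. We do not know which factors take which value. R. Tucker-Drob has shown that all $L^2$-Betti numbers of inner amenable groups vanish, see \cite{TD}, so it is natural to ask whether Theorem \ref{main} extends to factors with property $\Gamma$. We have not been able to decide this. Proposition \ref{decomp} uses that the coefficients $x_v$ commute with a whole copy of $R$, and an abelian central sequence algebra does not provide this. The numbers $\beta_k^{(2)}$ of the free group factors for $k\geq2$ are also not determined here. By Theorem \ref{cstar}, they can be computed from the reduced or from the full group $C^*$-algebra.
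\end{remark}

\begin{thebibliography}{HKSY26}

\bibitem[AK12]{AK} V. Alekseev and D. Kyed, \emph{Amenability and vanishing of $L^2$-Betti numbers: an operator algebraic approach}, J. Funct. Anal. 263 (2012); arXiv:1105.3406.

\bibitem[BFS14]{BFS} U. Bader, A. Furman and R. Sauer, \emph{Weak notions of normality and vanishing up to rank in $L^2$-cohomology}, Int. Math. Res. Not. (2014).

\bibitem[CG86]{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986), 189--215.

\bibitem[Con76]{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem[CS05]{CS} A. Connes and D. Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. 586 (2005), 125--168.

\bibitem[EL77]{EL} E. Effros and E. C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. 25 (1977), 1--34.

\bibitem[HKSY26]{HKSY} J. Huang, K. Kudaybergenov, F. Sukochev and B. Yan, \emph{Algebraic derivations and the first $L^2$-cohomology of free group factors}, arXiv:2611.32121.

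\bibitem[JS99]{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. 121 (1999), 359--413.

\bibitem[L\"uc02]{L} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Ped79]{Ped} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem[PV15]{PV} S. Popa and S. Vaes, \emph{Vanishing of the continuous first cohomology for ${\rm II}_1$ factors}, Int. Math. Res. Not. (2015); arXiv:1401.1186.

\bibitem[Tho08a]{l2coh} A. Thom, \emph{$L^2$-cohomology for von Neumann algebras}, Geom. Funct. Anal. 18 (2008), 251--270.

\bibitem[Tho08b]{rank} A. Thom, \emph{$L^2$-invariants and rank metric}, in: $C^*$-algebras and elliptic theory II, Birkh\"auser, 2008. Numbering refers to the arXiv version of July 2006.

\bibitem[TD26]{TD} R. Tucker-Drob, \emph{Vanishing of $\ell^2$-Betti numbers for inner amenable groups}, arXiv:2608.08150.

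\bibitem[Wei94]{W} C. Weibel, \emph{An introduction to homological algebra}, Cambridge University Press, 1994.

\bibitem[Wod90]{Wod} M. Wodzicki, \emph{Homological properties of rings of functional-analytic type}, Proc. Nat. Acad. Sci. USA 87 (1990), 4910--4911.

\end{thebibliography}

\end{document}
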